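\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}

\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Gr{{\mathfrak G}}
\newcommand\abs[1]{|#1|}
\newcommand\gen[1]{\left\langle#1\right\rangle}
\newcommand\sym[1]{\operatorname{Sym}(#1)}
\newcommand\alt[1]{\operatorname{Alt}(#1)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Uniform exponential growth is not a quasi-isometry invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilson~\cite{wilson} showed that the growth rates of a group of exponential growth, taken over all its finite generating sets, can accumulate at $1$. The growth is called uniform when they do not. Dyubina~\cite{dyubina} observed that wreath products with finite lamp groups of equal order share a Cayley graph.

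We construct a finitely generated amenable group $\Gamma$ such that, for a non-trivial finitely generated group $F$, the wreath product $F\wr\Gamma$ has uniform exponential growth exactly when $F$ is not perfect. This gives two groups with isomorphic Cayley graphs, both of exponential growth, only one of which grows uniformly.
\end{abstract}
\maketitle

\section{Introduction}
Exponential growth is invariant under quasi-isometry. To our knowledge it has remained open whether the same holds for \emph{uniform} exponential growth; see~\cite{harpe} for a survey of this notion. The two properties are equivalent for hyperbolic groups~\cite{koubi}, for linear groups in characteristic zero~\cite{emo} and for elementary amenable groups~\cite{osin}. The first groups for which they differ are due to Wilson~\cite{wilson}. Further examples were found by Bartholdi~\cite{bartholdi:wilson}, Brieussel~\cite{brieussel}, and Bartholdi and Erschler~\cite{be:ordering}, and Sauer and Schesler~\cite{ss} recently added Thompson's group $V$ to the list. We show here that uniformity is not determined by the Cayley graph, even among amenable groups.

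Our starting point is the device by which Siegenthaler~\cite[Section~6]{siegenthaler} obtained $2$-generated groups of Hausdorff dimension $1$, and which has its roots in~\cite{nn}. One spreads the generators of a group over many places, so that suitable translates overlap in a single place, and recovers the group there by taking commutators. Only the derived subgroup is recovered in this way, and we turn this limitation to our advantage. In a wreath product $F\wr\Gamma$ we spread each generator of $F$ over a coset of a very large finite subgroup of $\Gamma$. The resulting elements commute with so many others that balls grow slowly. If $F$ is perfect, they generate $F\wr\Gamma$ together with $\Gamma$. If $F$ is not perfect, a dimension count shows that no generating set grows slowly.

Section~\ref{sec_growth} collects the definitions, and the group $\Gamma$ is introduced in Section~\ref{sec_base}. Theorem~\ref{th_main} is stated in Section~\ref{sec_main}. In Section~\ref{sec_slow} we give a criterion for the existence of slowly growing generating sets, and in Section~\ref{sec_local} we verify it for perfect $F$. The lower bound for the other groups $F$, which completes the proof, occupies Section~\ref{sec_pr}.

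\section{Growth rates and wreath products}\label{sec_growth}
Groups act on the right, and $g^h=h^{-1}gh$. For a finite generating set $S$ of a group $G$, let $v_S(\ell)$ be the number of elements that are products of at most $\ell$ elements of $S\cup S^{-1}$. This function is submultiplicative, so we may set
\begin{align*}
\omega(G,S)=\lim_{\ell\to\infty}v_S(\ell)^{1/\ell}=\inf_{\ell\geq1}v_S(\ell)^{1/\ell},&&\omega(G)=\inf_S\omega(G,S).
\end{align*}
The group $G$ has \emph{exponential growth} if $\omega(G,S)>1$ for one, hence every, $S$. It has \emph{uniform exponential growth} if $\omega(G)>1$. Clearly $\omega(G)\geq\omega(H)$ for every quotient $H$ of $G$.

The \emph{wreath product} $F\wr\Lambda$ is the semidirect product of $\Lambda$ with the group of finitely supported functions $\varphi:\Lambda\to F$, where $\varphi^g(x)=\varphi(xg^{-1})$. We identify $F$ with the group of functions supported at $1$. The following facts are well known; the second is Dyubina's observation~\cite{dyubina}.

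\begin{proposition}\label{prop_wreath}
Let $\Lambda$ be an infinite finitely generated group.
\begin{enumerate}
\item If $F\neq1$ is finitely generated, then $F\wr\Lambda$ has exponential growth.
\item If $F_1$ and $F_2$ are finite groups of the same order, then $F_1\wr\Lambda$ and $F_2\wr\Lambda$ have isomorphic Cayley graphs for suitable finite generating sets.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $S$ generate $\Lambda$, let $s_1\cdots s_n$ be a geodesic word and let $1\neq f\in F$. The $2^n$ elements $f^{e_1}s_1\cdots f^{e_n}s_n$ with $e_i\in\{0,1\}$ are distinct, which gives (1). For (2), use the generating sets $S\cup(F_i\setminus\{1\})$. The neighbours of $\varphi g$ are obtained either by moving $g$ along an edge of the Cayley graph of $\Lambda$, or by changing $\varphi(g^{-1})$ to any other value. Hence a bijection $F_1\to F_2$ sending $1$ to $1$ induces an isomorphism of graphs.
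\end{proof}

\section{The base group}\label{sec_base}
Let $X=\{0,1\}$. For a finite word $u$ and a homeomorphism $g$ of $X^\N$, we denote by $u*g$ the homeomorphism that sends $ut$ to $u(tg)$ and fixes all points outside the cylinder $uX^\N$. The groups $\Sigma_k=\sym{X^k}$ and $A_k=\alt{X^k}$ act on $X^\N$ by changing the first $k$ letters. Thus $A_k\leq\Sigma_k\leq A_{k+1}$. To each $\pi$ in the simple group $A_3\cong\alt8$ we attach the homeomorphism
\begin{align*}
\tilde\pi=\prod_{j\geq0}(1^j00)*\pi,
\end{align*}
whose factors have disjoint supports. These elements form a finite group $B\cong A_3$.

\begin{definition}
We let $\Gamma$ be the group generated by $A_4$ and $B$.
\end{definition}

This imitates the definition of a spinal group, except that the tree structure of $X^\N$ is not preserved. Groups of a similar kind appear in~\cite{ks}.

\begin{lemma}\label{lem_gamma}
The group $\Gamma$ has the following properties.
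\begin{enumerate}
\item For every $k$ and every $u\in X^k$ we have $\Gamma=\gen{\Sigma_{k+4},\,u*B}$.
\item The centralizer of each non-trivial element of $\Gamma$ has infinite index.
\item $\Gamma$ is amenable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume that $A_k\leq\Gamma$ for some $k\geq4$, and let $w=1^{k-4}00$. A $3$-cycle $\gamma\in\Sigma_2$ is a non-trivial element of $A_3$, and $w*\gamma\in A_k$. Since $(w*\gamma)^{\tilde\pi}=w*\gamma^\pi$ and $A_3$ is simple, $\Gamma$ contains $w*A_3$. In particular it contains a $3$-cycle $(u_10,u_20,u_31)$ with distinct $u_i\in X^k$. Conjugating by $A_k$ gives all $3$-cycles of this form, and they generate $A_{k+1}$. By induction, $\Gamma$ contains every $\Sigma_k$. The claim now follows from the equality
\begin{align*}
\tilde\pi=(1^k*\tilde\pi)\prod_{j<k}(1^j00)*\pi,
\end{align*}
because the last product lies in $\Sigma_{k+4}$, and $u*B$ is conjugate to $1^k*B$ under $\Sigma_k$.

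(2) A non-trivial $g\in\Gamma$ moves some cylinder $uX^\N$ off itself. The centralizer of $g$ then meets the infinite subgroup $\bigcup_k u*\Sigma_k$ trivially.

(3) Call a map $ut\mapsto u't$ with $\abs u=\abs{u'}$ a \emph{replacement}. A homeomorphism has \emph{bounded type} if the number of $u\in X^k$ such that its restriction to $uX^\N$ is not a replacement is bounded in $k$, and if it is a replacement near all but finitely many points. Such homeomorphisms form a group. By a theorem of Juschenko, Nekrashevych and de la Salle~\cite[Theorem~4.2]{jns}, a group of homeomorphisms of bounded type is amenable if its group of germs at every point is amenable.

The element $\tilde\pi$ is a replacement near every point other than $1^\infty$, and on every cylinder $uX^\N$ with $u\in X^k$, $k\geq4$, unless $u$ starts with $1^{k-4}$. So $\Gamma$ consists of homeomorphisms of bounded type. On $1^kX^\N$ the element $\tilde\pi$ acts as $1^k*\tilde\pi$. By induction on word length, an element of $\Gamma$ is therefore a replacement near each point that does not end in $1^\infty$, and has the form $ut\mapsto u'(t\tilde\pi)$, with $\abs u=\abs{u'}$, near each point that does. Hence all groups of germs are finite.
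\end{proof}

\section{Main theorem}\label{sec_main}

\begin{theorem}\label{th_main}
Let $F$ be a non-trivial finitely generated group. Then $F\wr\Gamma$ has exponential growth, and
\begin{align*}
\omega(F\wr\Gamma)&=1&&\text{if $F$ is perfect,}\\
\omega(F\wr\Gamma)&\geq\sqrt[3]2&&\text{otherwise.}
\end{align*}
\end{theorem}

Combining this with Proposition~\ref{prop_wreath} and Lemma~\ref{lem_gamma}(3), we obtain the announced example.

\begin{corollary}\label{cor_qi}
The finitely generated amenable groups $C_{60}\wr\Gamma$ and $\alt5\wr\Gamma$ have isomorphic Cayley graphs for suitable finite generating sets. The first has uniform exponential growth, and the second has exponential growth that is not uniform. In particular, uniform exponential growth is not a quasi-isometry invariant.
\end{corollary}

\begin{remark}
Our examples are not finitely presented. We do not decide whether uniform exponential growth is a quasi-isometry invariant among finitely presented groups, nor whether it passes to subgroups of finite index.
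\end{remark}

\section{Construction of slowly growing generating sets}\label{sec_slow}

The method of this section is a variant of that of Bartholdi and Erschler~\cite{be:perm,be:ordering}, who place generators far apart along an orbit of the Grigorchuk group. Growth rates tending to $1$ in families of growing dimension are also the subject of~\cite{ss}. We give full proofs in the form we need.

For an automorphism $g$ of the binary tree, the section $g@u$ is defined by $(ut)g=(ug)(t(g@u))$. The first Grigorchuk group $\Gr$ is generated by the involution $a$, which changes the first letter, and by the involutions $b,c,d$, which fix the first letter and have sections $(a,c)$, $(a,d)$, $(1,b)$ respectively at $0$ and $1$. The set $\{1,b,c,d\}$ is a group. The group $\Gr$ is transitive on each $X^m$, and its growth function $v_\Gr$ is subexponential~\cite{grigorchuk}.

Word length in $\Gr$ satisfies $\abs{g@x}\leq(\abs g+1)/2$ for $x\in X$. So an element of length at most $2^i$ has its sections on level $i$ in $\{1,a,b,c,d\}$. These five elements have trivial section at $00$, whence
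\begin{align}\label{eq_section}
\abs g\leq2^i\quad\Longrightarrow\quad g@0^{i+2}=1.
\end{align}

The set $E=\{0^\infty,10^\infty,010^\infty,1010^\infty\}$ is invariant under $b,c,d$, and is mapped into itself by deletion of the first letter. For a word $w$ in $a,b,c,d$, let $O(w)$ be the set of points of $X^\N$ that are sent into $E$ by some prefix of $w$, the empty prefix included. Let $\delta(\ell)$ be the maximum of $\abs{O(w)}$ over words of length at most $\ell$. The next lemma is a version of the bound on inverted orbits in~\cite{be:perm}, and its proof uses weights as in~\cite{bartholdi:growth}.

\begin{lemma}\label{lem_orbit}
There is $\beta<1$ such that $\delta(\ell)=O(\ell^\beta)$.
\end{lemma}
\begin{proof}
Give $a,b,c,d$ the weights $3,5,4,3$, and write $\|w\|$ for the total weight of a word. Replace each maximal factor of $w$ in the letters $b,c,d$ by its product, erasing it if this product is trivial. The weight does not increase, and $O(w)$ is unchanged because $E$ is invariant under $b,c,d$.

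For $x\in X$, let $w_x$ be the word obtained by taking the section of the new word at $x$ letter by letter. The letters $b,c,d$ contribute $7,6,5$ respectively to $\|w_0\|+\|w_1\|$, whereas $ab,ac,ad$ have weights $8,7,6$. Every letter $b,c,d$ that is not initial is preceded by $a$. Thus
\begin{align*}
\|w_0\|+\|w_1\|\leq\tfrac78(\|w\|+3).
\end{align*}
Moreover $xt\in O(w)$ implies $t\in O(w_x)$, so $\abs{O(w)}\leq\abs{O(w_0)}+\abs{O(w_1)}$.

After $k$ repetitions we have $2^k$ words of total weight at most $(7/8)^k\|w\|+3\cdot2^k$. Each word $y$ satisfies $\abs{O(y)}\leq4(\|y\|+1)$. Therefore
\begin{align*}
\delta(\ell)\leq20\,(7/8)^k\ell+16\cdot2^k,
\end{align*}
and we conclude by taking $k=\lfloor\frac12\log_2\ell\rfloor$.
\end{proof}

\begin{definition}\label{def_local}
Let $I$ be a finite set, and let $G$ be a group containing $Q=\sym I$. A subgroup $L\leq G$ is \emph{local at} $T\subseteq I$ if
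\begin{itemize}
\item[(L1)] every $\sigma\in Q$ that fixes $T$ pointwise centralizes $L$, and
\item[(L2)] $L^\sigma$ centralizes $L$ for every $\sigma\in Q$ with $T\sigma\cap T=\emptyset$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop_slow}
Let $G$ be a group and let $n,D$ be positive integers. Assume that, for infinitely many $m$, the group $G$ is generated by a subgroup $Q=\sym{X^m}$ and a subgroup $L$ such that
\begin{itemize}
\item $L$ is local at a set $T$ of $n$ elements, and
\item $L$ has a finite generating set $S_L$ with $v_{S_L}(r)\leq(r+1)^D$ for all $r$.
\end{itemize}
Then $\omega(G)=1$.
\end{proposition}
\begin{proof}
Fix $\ell\geq1$ and set $j=\lceil\log_2(\ell+1)\rceil+2$, so that $2^j\leq8(\ell+1)$. Choose $m>j$ as in the statement with $2^{m-j}>n$, and a set $Z\subseteq X^{m-j}\setminus\{0^{m-j}\}$ of $n$ elements. After conjugating $L$ by an element of $Q$, we may assume that $T=0^jZ$.

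We regard $a,b,c,d$ as elements of $Q$. Let $R\leq Q$ be the symmetric group on the three vertices $0^m$, $0^ma$ and $0^mb$, and put
\begin{align*}
S=\{a,b,c,d\}\cup R\cup S_L.
\end{align*}
The $\Gr$-conjugates of $R$ generate a group whose orbits are permuted by $\Gr$. The orbit of $0^m$ contains the images of $0^m$ under $a,b,c,d$. It is therefore $\Gr$-invariant, and so equals $X^m$. A transitive group generated by transpositions is the full symmetric group. Hence $\gen S$ contains $Q$, and $S$ generates $G$.

For $u\in X^j$, choose $\sigma_u\in Q$ with $(0^jz)\sigma_u=uz$ for all $z\in Z$. By (L1), the map $\lambda\mapsto\lambda^{\sigma_u}$ on $L$ does not depend on this choice. By (L2), the groups $L^{\sigma_u}$ commute with one another. By (L1) again, they commute with all permutations supported in $X^j0^{m-j}$.

Consider a word $w$ of length at most $\ell$ in $S\cup S^{-1}$, and let $\bar w$ be the word formed by its letters $a,b,c,d$. Moving these letters to the right, we write $w$ as a product of elements $s^{g^{-1}}$ followed by $\bar w$, where $s\in R\cup S_L^{\pm1}$ and $g$ is a prefix of $\bar w$. By~\eqref{eq_section}, the elements $g^{-1}$, $ag^{-1}$ and $bg^{-1}$ of $\Gr$ have trivial section at $0^j$. This has two consequences.
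\begin{itemize}
\item If $s\in R$, then $s^{g^{-1}}$ is supported in $X^j0^{m-j}$, and each vertex it moves is a prefix of a point of $O(\bar w)$.
\item If $s\in S_L^{\pm1}$, then $s^{g^{-1}}=s^{\sigma_u}$ with $u=0^jg^{-1}$, and $u$ is a prefix of a point of $O(\bar w)$.
\end{itemize}
Collecting commuting factors, we obtain
\begin{align*}
w=\rho\cdot\prod_{u\in X^j}\lambda_u^{\sigma_u}\cdot\bar w
\end{align*}
in $G$. Here $\rho$ is a permutation of $X^j0^{m-j}$ that moves at most $\delta(\ell)$ vertices, each $\lambda_u\in L$ has length at most $\ell$, and at most $\delta(\ell)$ of the $\lambda_u$ are non-trivial. Counting the possibilities for the three factors gives
\begin{align*}
v_S(\ell)\leq\bigl(2^{2j}\bigr)^{\delta(\ell)}\cdot\bigl(2^j(\ell+1)^D\bigr)^{\delta(\ell)}\cdot v_\Gr(\ell)
\leq\bigl(8(\ell+1)\bigr)^{(D+3)\delta(\ell)}v_\Gr(\ell).
\end{align*}
Now $\omega(G)\leq v_S(\ell)^{1/\ell}$, and the $\ell$-th root of the right-hand side tends to $1$ by Lemma~\ref{lem_orbit}.
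\end{proof}

\section{Construction of local generators}\label{sec_local}

In a wreath product, a non-trivial finitely supported function is fixed by only finitely many translations. So in order to apply Proposition~\ref{prop_slow} to $F\wr\Gamma$, we need local generators of $\Gamma$ with a special property: those that avoid one given point of $I$ must generate a finite group.

Fix $m\geq3$ and let $I=X^m$. Let $W$ be the set of pairs $(x,J)$ with $x\in I$ and $J\subseteq I$. It has $2^k$ elements, where $k=m+2^m$, and we identify it with $X^k$ through an arbitrary bijection. The group $Q=\sym I$ acts faithfully on $W$ by $(x,J)\sigma=(x\sigma,J\sigma)$, and so becomes a subgroup of $\Sigma_k\leq\Gamma$. For distinct $x,y\in I$ we define the following elements and subgroups of $\Gamma$:
\begin{itemize}
\item $h_{x,y}\in\Sigma_k$ exchanges $(x,J)$ and $(y,J)$ for every $J$;
\item $t_x\in\Sigma_k$ exchanges $(x,J)$ and $(x,J\mathbin\triangle\{x\})$ for every $J$;
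\item $H_{x,y}\leq\Sigma_{k+4}$ is the symmetric group on the $32$ words in $\{(x,\emptyset),(y,\emptyset)\}X^4$;
\item $B_x=(x,I)*B$.
\end{itemize}
Conjugating any of these by $\sigma\in Q$ amounts to applying $\sigma$ to its indices. Each of them is supported on the cylinders $(x',J)X^\N$ in which $x'$ is one of its indices.

Choose distinct points $x_1,\dots,x_6,z\in I$, and set
\begin{align*}
T_0=\{x_1,\dots,x_6\},&&L_0=\gen{h_{x_1,x_2}}\times\gen{t_{x_3}}\times H_{x_4,x_5}\times B_{x_6}.
\end{align*}
The group $L_0$ is finite, and its order does not depend on $m$.

\begin{lemma}\label{lem_generate}
The group $L_0$ is local at $T_0$, and $\Gamma=\gen{Q,L_0}$.
\end{lemma}
\begin{proof}
A permutation that fixes $T_0$ pointwise commutes with $h_{x_1,x_2}$ and $t_{x_3}$, and acts trivially on the supports of $H_{x_4,x_5}$ and $B_{x_6}$. This is (L1). If $T_0\sigma\cap T_0=\emptyset$, then $L_0$ and $L_0^\sigma$ have disjoint supports, which gives (L2).

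The group $\gen{Q,L_0}$ contains all the $h_{x,y}$ and all the $t_y$. The conjugate of $t_y$ by $h_{x,y}$ exchanges $(x,J)$ and $(x,J\mathbin\triangle\{y\})$ for every $J$, and fixes the rest of $W$. Hence these elements generate a group that is transitive on the ordered pairs of elements of $W$ with distinct first coordinates. Since $H_{x_4,x_5}$ contains the transposition of $(x_4,\emptyset)$ and $(x_5,\emptyset)$, we obtain all of $\Sigma_k$. The $\Sigma_k$-conjugates of $H_{x_4,x_5}$ generate $\Sigma_{k+4}$, and Lemma~\ref{lem_gamma}(1) finishes the proof.
\end{proof}

\begin{lemma}\label{lem_finite}
Let $K\leq\Gamma$ be generated by the stabilizer of $z$ in $Q$ and by all the groups $L_0^\sigma$ with $\sigma\in Q$ and $z\notin T_0\sigma$. Then $K$ is finite.
\end{lemma}
\begin{proof}
Split $W$ into $W_0=\{(x,J):z\notin J\}$ and $W_1=\{(x,J):z\in J\}$. Every generator of $K$ preserves $W_0X^\N$ and $W_1X^\N$. The groups $B_x$ act trivially on the first of these sets, so $K$ acts on it through $\sym{W_0X^4}$. The groups $H_{x,y}$ act trivially on the second, so $K$ acts on it through $B^{W_1}\rtimes\sym{W_1}$. Both groups are finite.
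\end{proof}

We can now spread the generators of $F$ over cosets of $K$.

\begin{proposition}\label{prop_perfect}
If $F$ is a finitely generated perfect group, then $\omega(F\wr\Gamma)=1$.
\end{proposition}
\begin{proof}
Let $F=\gen{f_1,\dots,f_e}$, and keep the notation above. We claim that there are $y_1,\dots,y_e\in\Gamma$ such that the sets $y_iKQ$ are pairwise disjoint and the groups $K_i=y_iKy_i^{-1}$ intersect pairwise trivially. Indeed, choose the $y_i$ one after the other. As $K$ and $Q$ are finite, the first condition excludes finitely many values of $y_i$. The second excludes finitely many cosets of centralizers of non-trivial elements, which have infinite index by Lemma~\ref{lem_gamma}(2). By B.~H.~Neumann's lemma~\cite{neumann}, no group is a finite union of cosets of subgroups of infinite index. This proves the claim.

Let $\varphi_i\in F\wr\Gamma$ be the function equal to $f_i$ on $y_iK$ and to $1$ elsewhere. It is centralized by $K$. Its $Q$-conjugates take their values in $\gen{f_i}$ and are supported in $y_iKQ$. Therefore all the $Q$-conjugates of $\varphi_1,\dots,\varphi_e$ commute with one another. Set
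\begin{align*}
L=\gen{L_0,\varphi_1,\dots,\varphi_e},&&T=T_0\cup\{z\}.
\end{align*}

We first show that $Q$ and $L$ generate $F\wr\Gamma$. By Lemma~\ref{lem_generate}, the group $\gen{Q,L}$ contains $\Gamma$. So it contains $\psi_i=y_i\varphi_iy_i^{-1}$, which is the function equal to $f_i$ on $K_i$ and to $1$ elsewhere. For $i\neq i'$, the supports of $\psi_i$ and $\psi_{i'}$ can only meet at $1$. Thus $[\psi_i,\psi_{i'}]$ is the element $[f_i,f_{i'}]$ of the subgroup $F$ of functions supported at $1$. Conjugation by $\psi_i$ acts on this subgroup as conjugation by $f_i$. It follows that $\gen{Q,L}$ contains the normal closure in $F$ of the commutators $[f_i,f_{i'}]$, which is $F'=F$. Hence $\gen{Q,L}=F\wr\Gamma$.

Next, $L$ is local at $T$. A permutation that fixes $T$ pointwise centralizes $L_0$, and it centralizes the $\varphi_i$ because it lies in $K$. Assume now that $T\sigma\cap T=\emptyset$. Then $L_0^\sigma$ commutes with $L_0$, and the $\varphi_i^\sigma$ commute with the $\varphi_{i'}$. Moreover, $z$ lies neither in $T_0\sigma$ nor in $T_0\sigma^{-1}$, so $K$ contains both $L_0^\sigma$ and $L_0^{\sigma^{-1}}$. Thus $L_0^\sigma$ commutes with the $\varphi_i$, and $L_0$ commutes with the $\varphi_i^\sigma$.

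Finally, $L_0\leq K$, so $L$ is a quotient of $L_0\times\Z^e$. Its generating set $S_L=L_0\cup\{\varphi_1,\dots,\varphi_e\}$ satisfies $v_{S_L}(r)\leq\abs{L_0}(2r+1)^e$. Hence $v_{S_L}(r)\leq(r+1)^D$ for some $D$ independent of $m$, and Proposition~\ref{prop_slow} applies with $n=7$.
\end{proof}

\section{Proof of the main theorem}\label{sec_pr}

It remains to treat lamp groups that are not perfect. The only properties of $\Gamma$ needed here are that it is infinite and amenable. The point of the argument is that an arbitrary generating set may need very long words to light a single lamp, but that this cost can be shared among all the lamps of a F\o lner set.

\begin{proposition}\label{prop_abelian}
Let $\Lambda$ be an infinite finitely generated amenable group, and let $p$ be a prime. Then $\omega(C_p\wr\Lambda)\geq\sqrt[3]2$.
\end{proposition}
\begin{proof}
Write $C_p\wr\Lambda=M\rtimes\Lambda$, and regard the group $M$ of finitely supported functions as a vector space over $\Z/p\Z$. Let $S$ be a finite generating set, and write each $s\in S$ as $s=\mu_s\bar s$ with $\mu_s\in M$ and $\bar s\in\Lambda$.

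Consider the connected graph with vertex set $\Lambda$ that has, for each $g\in\Lambda$ and $s\in S$, an edge from $g$ to $g\bar s$. Loops and multiple edges are allowed. This edge has \emph{label} $s$ and \emph{value} $g\mu_sg^{-1}\in M$. When it is traversed backwards, the label is inverted and the value is negated. The value of a path is the sum of the values of its edges. If a closed path based at $g$ spells the word $w$, then $w$ represents an element of $M$, and the value of the path is $gwg^{-1}$.

Fix $\varepsilon>0$, and a word $w_0$ representing a non-trivial function $\mu$ supported at $1$. Let $\Theta\subseteq\Lambda$ be a finite connected set that contains the closed path spelling $w_0$ from $1$. Since $\Lambda$ is infinite, $\Theta$ may be taken arbitrarily large. By amenability there is a finite non-empty set $\Omega$ with $\abs{\Omega\Theta}\leq(1+\varepsilon)\abs\Omega$. The subgraph induced on $\Omega\Theta$ then has a connected component $Y$ for which
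\begin{align}\label{eq_folner}
N\leq(1+\varepsilon)n,\qquad\text{where $N=\abs Y$ and $n=\abs{Y\cap\Omega}$}.
\end{align}
For each $g\in Y\cap\Omega$, the connected set $g\Theta$ lies in $Y$. So $N\geq\abs\Theta$, and $Y$ contains a closed path of value $g\mu g^{-1}$. These $n$ values are linearly independent.

Choose a spanning tree of $Y$. For an edge $f$ of $Y$ outside the tree, let $\nu(f)$ be the value of the cycle formed by $f$ and the tree. The value of any closed path in $Y$ is the sum of the $\nu(f)$, each multiplied by the signed number of times the path traverses $f$. The $\nu(f)$ therefore span a space of dimension at least $n$, and we can pick a set $\mathcal E$ of $n$ edges outside the tree on which $\nu$ takes linearly independent values.

Let $J\subseteq\mathcal E$. The sum modulo $2$ of the cycles belonging to the edges of $J$ is a subgraph in which all degrees are even, and whose edges outside the tree are exactly those of $J$. Add to it two copies of every tree edge that it does not contain. The result is connected, contains all vertices of $Y$, has even degrees, and has at most $n+2N$ edges. It admits an Euler circuit, which we base at a vertex $g_0\in Y$ chosen independently of $J$. This gives a closed path in $Y$ of length at most $n+2N$ and of value $\sum_{f\in J}\pm\nu(f)$.

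By linear independence, distinct subsets $J$ give distinct values. The words spelled by these paths thus represent $2^n$ distinct elements, and~\eqref{eq_folner} yields
\begin{align*}
v_S\bigl(\lfloor(3+2\varepsilon)n\rfloor\bigr)\geq2^n.
\end{align*}
Since $n\geq\abs\Theta/(1+\varepsilon)$ can be made arbitrarily large, we obtain $\omega(C_p\wr\Lambda,S)\geq2^{1/(3+2\varepsilon)}$. Letting $\varepsilon$ tend to $0$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}]
The group $F\wr\Gamma$ has exponential growth by Proposition~\ref{prop_wreath}(1). If $F$ is perfect, then $\omega(F\wr\Gamma)=1$ by Proposition~\ref{prop_perfect}. Otherwise $F$, being finitely generated, maps onto $C_p$ for some prime $p$. Then $F\wr\Gamma$ maps onto $C_p\wr\Gamma$. As $\Gamma$ is infinite and amenable by Lemma~\ref{lem_gamma}, Proposition~\ref{prop_abelian} gives
\begin{align*}
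\omega(F\wr\Gamma)\geq\omega(C_p\wr\Gamma)\geq\sqrt[3]2.
\end{align*}
\end{proof}

\end{document}
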